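\documentclass{amsart}
\usepackage{amssymb}

\newtheoremstyle{slanted}{}{}{\slshape}{}{\bfseries}{.}{ }%
  {{\mdseries\thmnumber{(#2) }}\thmname{#1}}
\newtheoremstyle{upright}{}{}{\upshape}{}{\bfseries}{.}{ }%
  {{\mdseries\thmnumber{(#2) }}\thmname{#1}}
\newtheoremstyle{headed}{}{}{\upshape}{}{\bfseries}{.}{ }%
  {{\mdseries\thmnumber{(#2) }}\thmnote{#3}}
\newtheoremstyle{lettered}{}{}{\slshape}{}{\bfseries}{.}{ }{\thmnote{#3}}

\theoremstyle{slanted}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lem}[prp]{Lemma}
\newtheorem{cor}[prp]{Corollary}
\theoremstyle{upright}
\newtheorem{dfn}[prp]{Definition}
\newtheorem{obs}[prp]{Observation}
\newtheorem{rmk}[prp]{Remark}
\theoremstyle{headed}
\newtheorem{hpg}[prp]{}
\theoremstyle{lettered}
\newtheorem*{main}{}

\newcommand{\Ab}{\mathsf{Ab}}
\newcommand{\Inj}{\mathsf{Inj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
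\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Kdim}{\operatorname{Kdim}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Cb}{\overline{\mathcal{C}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\lora}{\longrightarrow}

\title{Injective functors and asymmetric noetherian domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Holm identified the injective functors on a category of finitely
  presented modules with certain pure injective modules. We start from
  a Hom-finite category and construct an Ore domain whose injective
  torsion modules correspond, after an extension of scalars, to the
  injective functors. The construction works on both sides at once and
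  preserves the noetherian property. It gives negative answers to three
  old questions about two-sided noetherian rings. The left and right
  Krull dimensions of a simple noetherian domain can be any two nonzero
  countable ordinals. Both can be infinite while the global dimension
  is two. Finally, a simple noetherian domain can have injective
  dimension one on the right and infinite injective dimension on the
  left.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\C$ be a small preadditive category. The functor categories
$(\C,\Ab)$ and $(\C^\op,\Ab)$ play the roles of right and left modules
over a ring with several objects \cite{Mitchell}. If $\C$ is an additive
category of finitely presented modules over a ring $R$, then some of the
functors can be identified with $R$-modules. Lenzing \cite{Lenzing} did
this for the flat functors. Holm \cite[thm.~A]{Holm} did it for the
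injective functors, which correspond to the pure injective modules with
cosupport in $\C$. He then compared the noetherian property of $\C$ with
a relative noetherian property of $R$.

In those results the ring is given. Here the category is given, and we
construct a ring over which the injective functors become injective
modules. Such a ring is useful because the two sides of a noetherian
category are easily made different. For instance, on the ordered set
$\NN$ the covariant representable functors have Krull dimension one,
while the contravariant ones have finite length. For a unital ring $A$
that is noetherian on both sides, the following questions have been
studied for a long time.
\begin{enumerate}
\item Are the left and right Krull dimensions of $A$ equal?
\item If $A$ has finite global dimension, is its Krull dimension at most
  its global dimension?
\item If $A$ has finite injective dimension on one side, does it have
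  finite injective dimension on the other side?
\end{enumerate}
The first two are among the test problems in the appendix of
Goodearl--Warfield \cite{GW}. The third goes back to Zaks \cite{Zaks}.
We know of no earlier counterexample to any of them. We show that all
three have negative answers, even for simple domains.

Fix a field $k$. By an \textsl{order} we mean a small $k[t]$-linear
category $\C$ whose Hom-modules are free of finite rank. Every
Hom-finite $k$-category $\mathcal H$ gives an order $\mathcal H[t]$. For
a division $k$-algebra $D$, we write $\C_D$ for the extension of scalars
to $D$, and $\Cb_D$ for the reduction of $\C_D$ modulo $t$; see
\eqref{notation}. In Section \ref{sec:construction} we construct the
ring, and in Section \ref{sec:torsion} we prove the next two results.

\begin{main}[Theorem A]
  For every order $\C$ there are a division $k$-algebra $D$ and a
  $k$-algebra $A$, which is a left and right Ore domain, with the
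  following properties.
  \begin{enumerate}
  \item[(a)] The category of torsion right $A$-modules is equivalent to
    the category of functors in $(\C_D,\Ab)$ on which $t$ acts locally
    nilpotently.
  \item[(b)] Injective hulls of torsion modules are torsion. Taking the
    kernel of $t$ gives a bijection from the isomorphism classes of
    injective torsion right $A$-modules to the isomorphism classes in
    $\Inj(\Cb_D,\Ab)$.
  \item[(c)] If every object of $\C$ is isomorphic to infinitely many
    other objects, then $A$ is a simple ring.
  \end{enumerate}
  Parts {\upshape(a)} and {\upshape(b)} also hold for left modules and
  contravariant functors.
\end{main}

\begin{main}[Theorem B]
  Let $P_x=\Cb_D(x,-)$ and $P^x=\Cb_D(-,x)$. The domain $A$ from
  Theorem A satisfies:
  \begin{enumerate}
  \item[(a)] It is right noetherian if and only if every $P_x$ is
    noetherian, and in that case
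    $\Kdim A_A=\sup_x\,(\Kdim P_x+1)$.
  \item[(b)] Its injective dimension is
    $\id A_A=1+\id\bigl(\coprod_x P_x\bigr)$, where the last dimension
    is taken in $(\Cb_D,\Ab)$.
  \item[(c)] If $A$ is noetherian, then its global dimension is the
    supremum of the integers $n$ such that $\Tor^{\C_D}_n(N,L)\neq0$ for
    a quotient $N$ of some $P_x$ and a quotient $L$ of some $P^y$.
  \end{enumerate}
  Parts {\upshape(a)} and {\upshape(b)} also hold on the left, with
  $P^x$ in place of $P_x$.
\end{main}

In Section \ref{sec:orders} we study two families of orders, and in
Section \ref{sec:domains} we apply Theorems A and B to them. The domains
below exist over every field $k$.

\begin{main}[Theorem C]
  For all countable ordinals $\rho,\lambda\geqslant1$ there is a simple
  noetherian domain with right Krull dimension $\rho$ and left Krull
  dimension $\lambda$.
\end{main}

A noetherian ring that is artinian on one side is artinian on the other,
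so Theorem C realizes every possible unequal pair of countable ordinals.
Jategaonkar \cite{Jat74} proved that the two dimensions agree if the
ring is fully bounded on both sides. Corollary \eqref{cor:bounded} shows
that one side is not enough, and hence that full boundedness is not a
symmetric condition for noetherian rings.

\begin{main}[Theorem D]
  For all countable ordinals $\rho,\lambda\geqslant2$ there is a simple
  noetherian domain of global dimension two with right Krull dimension
  $\rho$ and left Krull dimension $\lambda$.
\end{main}

The number two is optimal: by Chatters \cite{Chatters}, a hereditary
noetherian ring has Krull dimension at most one. Question (2) has a
positive answer for various classes of PI rings and fully bounded rings;
see Resco--Small--Stafford \cite{RSS}, Goodearl--Small \cite{GS}, and
Brown--Warfield \cite{BW}. For rings that are noetherian on one side
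only, counterexamples come from the principal right ideal domains of
Jategaonkar \cite{Jat69}.

\begin{main}[Theorem E]
  For every integer $n\geqslant1$ there is a simple noetherian domain
  $A$, of Krull dimension one on both sides, with $\id A_A=n$ and
  $\id{}_AA=\infty$.
\end{main}

The two injective dimensions of a noetherian ring are equal if both are
finite \cite[lem.~A]{Zaks}, and a noetherian ring that is self-injective
on one side is quasi-Frobenius. Thus Theorem E realizes every possible
unequal pair. In particular, neither half of the definition of an
Iwanaga--Gorenstein ring can be omitted.

The domain $A$ is the intersection of a division ring with a ring of
matrices over power series. Intersecting a field with a prescribed
completion is a classical way to build commutative noetherian domains;
see Ferrand--Raynaud \cite{FR}, Lech \cite{Lech}, and Heitmann
\cite{Heitmann}. We borrow that idea, together with Cohn's free fields
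\cite{Cohn}. The step that makes it work for categories is Proposition
\eqref{prp:field}. It embeds a free field in a ring with infinitely many
idempotents in such a way that every polar part is attained.

\section{Preliminaries}

This section fixes the notation and states the standard facts that we
use.

\begin{hpg}[Setup]
  Throughout, $k$ is a field, $t$ is a central indeterminate, and $\C$
  is an order with set of objects $X$. We assume that $X$ is not empty
  and that no object is zero. A noetherian ring is noetherian on both
  sides, and $\NN=\{0,1,2,\dots\}$.
\end{hpg}

\begin{hpg}[Notation]\label{notation}
  Let $\Lambda=\bigoplus_{x,y\in X}\C(x,y)$, with product
  $fg=g\circ f$ for composable morphisms and $fg=0$ otherwise. Let $e_x$
  be the identity of $x$, and set $e_F=\sum_{x\in F}e_x$ for a finite
  subset $F\subseteq X$. For a division $k$-algebra $D$, set
  \[
    \Lambda_D=\Lambda\otimes_kD
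    \qquad\text{and}\qquad
    \Gamma=\Lambda_D/t\Lambda_D .
  \]
  The categories $\C_D$ and $\Cb_D$ have object set $X$ and morphism
  groups $e_x\Lambda_De_y$ and $e_x\Gamma e_y$.

  A right module $M$ over $\Lambda_D$ or $\Gamma$ is always required to
  satisfy $M=\bigoplus_xMe_x$, and similarly on the left. Then right
  modules are the same as covariant additive functors, and left modules
  are the same as contravariant ones. In particular, $P_x=e_x\Gamma$ and
  $P^x=\Gamma e_x$. The \textsl{support} of $M$ is the set of $x$ with
  $Me_x\neq0$.
\end{hpg}

\begin{hpg}[Krull dimension]\label{krull}
  One sets $\Kdim0=-1$. For an ordinal $\alpha$, one has
  $\Kdim M\leqslant\alpha$ if, in every descending sequence of
  submodules of $M$, all but finitely many factors have Krull dimension
  less than $\alpha$. The dimension depends only on the lattice of
  submodules. It exists for noetherian modules, and
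  $\Kdim M=\max\{\Kdim N,\Kdim M/N\}$ for $N\subseteq M$; see
  \cite[chap.~6]{MR}. For noetherian $M$, the definition gives:
  \begin{enumerate}
  \item[(a)] If $\Kdim M/N<\alpha$ for every nonzero submodule $N$, then
    $\Kdim M\leqslant\alpha$.
  \item[(b)] If some descending sequence in $M$ has infinitely many
    factors of Krull dimension at least $\alpha$, then
    $\Kdim M>\alpha$.
  \end{enumerate}
\end{hpg}

\begin{hpg}[Free fields]\label{free}
  Let $\Xi$ be a set. An $n\times n$ matrix over the free algebra
  $k\langle\Xi\rangle$ is \textsl{full} if it is not the product of an
  $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix. By Cohn
  \cite[\S7.5]{Cohn}, the universal localization of $k\langle\Xi\rangle$
  at the full matrices is a division $k$-algebra $D$ that contains
  $k\langle\Xi\rangle$. It is called the \textsl{free field} on $\Xi$.

  Thus full matrices are invertible over $D$, and every homomorphism
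  from $k\langle\Xi\rangle$ that makes all full matrices invertible
  extends to $D$. If $\Xi$ is infinite and $|\Xi|\geqslant|k|$, then
  $|D|=|\Xi|$.
\end{hpg}

\begin{hpg}[Ore domains]
  Let $A$ be a left and right Ore domain with division ring of fractions
  $Q$. On either side, $Q$ is flat over $A$ and is the injective hull of
  $A$. A module is \textsl{torsion} if each of its elements is
  annihilated by a nonzero element of $A$; equivalently, its tensor
  product with $Q$ is zero.
\end{hpg}

\section{The domain of an order}\label{sec:construction}

In this section we construct two rings $S\subseteq B$ and a division
subring $Q$ of $B$. The domain of Theorem A is $Q\cap S$.

\begin{hpg}[Construction]\label{construction}
  Choose a set $\Xi$ of cardinality
  $\kappa=\max\{\aleph_0,|k|,|X|\}$, and let $D$ be the free field on
  $\Xi$. Set $\OO=D[[t]]$ and $K=D((t))$, and define
  \[
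    S=D\oplus(\Lambda\otimes_{k[t]}\OO)
    \ \subseteq\
    B=D\oplus(\Lambda\otimes_{k[t]}K).
  \]
  The product is $(d+b)(d'+b')=dd'+(db'+bd'+bb')$, where $D$ acts on
  both sides of $\Lambda\otimes_{k[t]}K$ through $D\subseteq K$. These
  are unital $k$-algebras in which $D$ commutes with $\Lambda$. Let
  $\varepsilon\colon B\to D$ be the projection.

  For a finite set $F\subseteq X$, the idempotent $e_F$ is central in
  the subring $B_F=D\oplus(e_F\Lambda e_F\otimes_{k[t]}K)$, and there is
  a ring isomorphism
  \begin{equation*}\tag{$*$}
    B_F\lora D\times(e_F\Lambda e_F\otimes_{k[t]}K),
    \qquad b\longmapsto(\varepsilon(b),e_Fb).
  \end{equation*}
  The ring $B$ is the directed union of the subrings $B_F$. Finally, let
  $U$ be the set of elements
  \[
    u_{F,m}=(1-e_F)+t^me_F \qquad (F\subseteq X\text{ finite},\ m\in\NN).
  \]
  They lie in $S$, commute with $D$, and are invertible in $B$. Note
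  that $1\in U$.
\end{hpg}

\begin{lem}\label{lem:U}
  The following hold.
  \begin{enumerate}
  \item[(a)] For every $b\in B$ there is $u\in U$ with $ub=bu\in S$.
  \item[(b)] For $u=u_{F,m}$ one has $uS=(1-e_F)S\oplus t^me_FS$, and
    hence $S/uS\cong e_F\Lambda_D/t^me_F\Lambda_D$.
  \end{enumerate}
\end{lem}

\begin{proof}
  ``(a)'': Choose $F$ with $b\in B_F$. The element $u=u_{F,m}$ is
  central in $B_F$, and $ub=\varepsilon(b)(1-e_F)+t^me_Fb$ lies in $S$
  for large $m$.

  ``(b)'': Use $u(1-e_F)=1-e_F$, $ue_F=t^me_F$, and
  $e_FS=e_F\Lambda\otimes_{k[t]}\OO$.
\end{proof}

The subring $D$ of $B$ lies inside $S$. We now find a second copy of $D$
in $B$ that is as far from $S$ as possible. It is a deformation of the
first copy, and the two agree at $t=1$.

\begin{prp}\label{prp:field}
  There is a division $k$-subalgebra $Q$ of $B$ such that:
  \begin{enumerate}
  \item[(a)] $B=Q+S$.
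  \item[(b)] For every $u\in U$ there is a nonzero $d\in D$ with
    $du\in Q$.
  \end{enumerate}
\end{prp}

\begin{proof}
  Set $Z=\Lambda\otimes_{k[t]}(t-1)D[t,t^{-1}]\subseteq B$. The set
  $U\times Z$ has cardinality at most $\kappa$, so there is a surjection
  $\Xi\to U\times Z$, say $\xi\mapsto(u_\xi,z_\xi)$. Define a
  homomorphism of $k$-algebras by
  \[
    \varphi\colon k\langle\Xi\rangle\lora B,
    \qquad \varphi(\xi)=\xi u_\xi+z_\xi .
  \]
  We claim that $\varphi(M)$ is invertible for every full $n\times n$
  matrix $M$.

  Only finitely many variables $\xi$ occur in $M$. Choose $F$ such that
  $B_F$ contains $u_\xi$ and $z_\xi$ for all of them, and set
  $H=e_F\Lambda e_F$. By $(*)$ it suffices to invert the two matrices
  $\varepsilon\varphi(M)$ and $M'=e_F\varphi(M)$. Since
  $\varepsilon\varphi(\xi)=\xi$, the first one is $M$, which is
  invertible over $D$.

  The matrix $M'$ has entries in $H\otimes_{k[t]}D[t,t^{-1}]$. The
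  substitution $t=1$ is a ring homomorphism from this ring to
  $H/(t-1)H\otimes_kD$, and it maps $e_F\varphi(\xi)$ to $e_F\otimes\xi$
  for each of our variables. Hence it maps $M'$ to the invertible matrix
  $e_F\otimes M$.

  The $k[t]$-module $\operatorname{M}_n(H)$ is free of finite rank. After
  a choice of basis, left multiplication by $M'$ on
  $\operatorname{M}_n(H)\otimes_{k[t]}D[t,t^{-1}]$ is therefore given by
  a square matrix $N$ over $D[t,t^{-1}]$, and $N(1)$ is invertible over
  $D$. Suppose that $Nv=0$ for a nonzero column $v$ over $D[t,t^{-1}]$.
  After dividing by a power of $t-1$, we may assume that $v(1)\neq0$.
  This contradicts $N(1)v(1)=0$. As $D[t,t^{-1}]$ is an Ore domain, it
  follows that $N$ is invertible over its division ring of fractions,
  and hence over $K$. So left multiplication by $M'$ is bijective on the
  ring $\operatorname{M}_n(H\otimes_{k[t]}K)$, which means that $M'$ is
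  invertible. This proves the claim.

  By \eqref{free}, the map $\varphi$ extends to $D$. Let $Q=\varphi(D)$.

  ``(a)'': One has $K=\OO+(t-1)D[t,t^{-1}]$, because a polar part $p$
  can be written as $p(1)+(p-p(1))$. Thus $B=S+Z$. Given $z\in Z$,
  choose $\xi$ with $(u_\xi,z_\xi)=(1,z)$. Then
  $z=\varphi(\xi)-\xi\in Q+S$.

  ``(b)'': Choose $\xi$ with $(u_\xi,z_\xi)=(u,0)$. Then
  $\xi u=\varphi(\xi)\in Q$.
\end{proof}

\begin{dfn}\label{dfn:A}
  Fix $Q$ as in Proposition \eqref{prp:field}, and set
  \[
    A=Q\cap S .
  \]
  For each $u\in U$, fix an element $a_u=du$ as in
  \eqref{prp:field}(b). It is a nonzero element of $A$. Since $d$ is a
  unit of $S$ that commutes with $u$, one has $a_uS=uS$ and $Sa_u=Su$.
\end{dfn}

From now on we only use properties of $A\subseteq S\subseteq B$ that are
left-right symmetric. Every result on right modules in this section and
the next thus has a left-hand version with the same proof.

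\begin{prp}\label{prp:basic}
  The following hold.
  \begin{enumerate}
  \item[(a)] $A$ is a left and right Ore domain with division ring of
    fractions $Q$.
  \item[(b)] There is an isomorphism of $A$-bimodules $Q/A\cong B/S$. In
    particular, $A\neq Q$.
  \item[(c)] For every nonzero $a\in A$ one has $A\cap aS=aA$ and
    $A+aS=S$. Hence $A/aA\cong S/aS$.
  \item[(d)] $S$ is flat as a right $A$-module, and the natural map
    $L\to S\otimes_AL$ is bijective for every torsion left $A$-module
    $L$.
  \end{enumerate}
\end{prp}

\begin{proof}
  ``(a)'': Let $q\in Q$, and choose $u\in U$ with $uq=qu\in S$. Then
  $a_uq$ and $qa_u$ lie in $Q\cap S=A$.

  ``(b)'': This follows from $B=Q+S$. Note that $B\neq S$, since
  $\Lambda\neq0$.

  ``(c)'': Multiply the equations $Q\cap S=A$ and $Q+S=B$ on the left by
  $a$, which is a unit of $Q$. This gives $Q\cap aS=aA$ and $Q+aS=B$.
  Now intersect both equations with $S$.

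  ``(d)'': The bimodule $S/A\cong B/Q$ is a right vector space over $Q$.
  So it is flat as a right $A$-module, and $(S/A)\otimes_AL=0$. Both
  assertions follow from the exact sequence $0\to A\to S\to S/A\to0$.
\end{proof}

\section{Torsion modules and injective functors}\label{sec:torsion}

In this section we describe the torsion modules over $A$ and prove
Theorems A and B.

\begin{dfn}
  Let $\T$ be the Grothendieck category of right $\Lambda_D$-modules on
  which $t$ acts locally nilpotently. For $T\in\T$, let $\Ker_tT$ be the
  kernel of $t$ on $T$. It is a $\Gamma$-module and an essential
  submodule of $T$.
\end{dfn}

Power series act on an object of $\T$ by truncation, so such an object is
a right $S$-module. By Lemma \eqref{lem:U}(b), an element $v$ of an
$S$-module is annihilated by $u_{F,m}$ if and only if $v=ve_F$ and
$vt^me_F=0$. Hence $\T$ is the category of right $S$-modules in which
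every element is annihilated by some $u\in U$. Finitely many elements of
such modules are annihilated by a common $u$.

\begin{lem}\label{lem:torsion}
  Restriction of scalars is an equivalence from $\T$ to the category of
  torsion right $A$-modules. Every $A$-submodule of an object of $\T$ is
  an $S$-submodule.
\end{lem}

\begin{proof}
  An element that is annihilated by $u$ is annihilated by $a_u$, so the
  objects of $\T$ are torsion.

  Let $v_1,\dots,v_r$ be elements of objects of $\T$, and let $s\in S$.
  Choose $u\in U$ with $v_iu=0$ for all $i$. By Proposition
  \eqref{prp:basic}(c) one has $S=A+uS$, so there is $a\in A$ with
  $v_is=v_ia$ for all $i$. The case $r=1$ shows that $A$-submodules are
  $S$-submodules. The case $r=2$ shows that $A$-linear maps are
  $S$-linear.

  Let $a\in A$ be nonzero. For $s\in S$ there is $u\in U$ with
  $a^{-1}su\in S$, that is, $su\in aS$. Thus $A/aA\cong S/aS$ comes from
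  $\T$. Every torsion module is a quotient of a coproduct of modules
  $A/aA$, and so it comes from $\T$ as well.
\end{proof}

We identify $\T$ with the category of torsion right $A$-modules.

\begin{lem}\label{lem:injective}
  Every injective object $E$ of $\T$ is an injective $A$-module.
\end{lem}

\begin{proof}
  We use Baer's criterion. Let $f\colon I\to E$ be a homomorphism from a
  nonzero right ideal. Choose nonzero elements $a\in I$ and $a'\in A$
  with $f(a)a'=0$. Then $f$ factors through $I/aa'A$, which is a
  submodule of the torsion module $A/aa'A$. The induced map extends to
  $A/aa'A$, and hence $f$ extends to $A$.
\end{proof}

\begin{lem}\label{lem:faithful}
  A torsion module with infinite support is faithful.
\end{lem}

\begin{proof}
  Let $T$ be such a module and let $a\in A$ be nonzero. Since $Q$ is a
  division ring, $\varepsilon(a)\neq0$. Choose $F$ with $a\in B_F$, and
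  choose $y\notin F$ with $Te_y\neq0$. Then $a$ acts on $Te_y$ as the
  invertible scalar $\varepsilon(a)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem A}]
  ``(a)'': This is Lemma \eqref{lem:torsion}.

  ``(b)'': A torsion module embeds in an injective object of $\T$. By
  Lemma \eqref{lem:injective}, its injective hull over $A$ is therefore
  torsion.

  The functor $\Ker_t$ is right adjoint to the exact inclusion of the
  $\Gamma$-modules into $\T$, so it preserves injective objects. An
  injective $E\in\T$ is the injective hull of $\Ker_tE$, and is thus
  determined by it. Conversely, let $N$ be an injective $\Gamma$-module
  with injective hull $E$ in $\T$. Then $\Ker_tE$ is an essential
  extension of $N$ as a $\Gamma$-module, so it equals $N$.

  ``(c)'': The support of a module is closed under isomorphisms in $\C$.
  By the hypothesis and Lemma \eqref{lem:faithful}, every nonzero
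  torsion module is faithful. If $I$ is a nonzero ideal, then $A/I$ is
  torsion and not faithful, so $I=A$.
\end{proof}

\begin{lem}\label{lem:filtration}
  The following hold.
  \begin{enumerate}
  \item[(a)] Each $P_x$ is isomorphic to $A/aA$ for some nonzero
    $a\in A$.
  \item[(b)] For every nonzero right ideal $I$, the module $A/I$ has a
    finite filtration whose factors are quotients of modules $P_x$.
  \end{enumerate}
\end{lem}

\begin{proof}
  For $u=u_{F,m}$ one has $A/a_uA\cong e_F\Lambda_D/t^me_F\Lambda_D$, by
  \eqref{prp:basic}(c) and \eqref{lem:U}(b). The choice $F=\{x\}$ and
  $m=1$ gives (a). In general this module has a finite filtration with
  factors $P_x$, because $t$ is a non-zerodivisor on $\Lambda_D$. The
  generator of $A/I$ is annihilated by some $u$, so $A/I$ is a quotient
  of $A/a_uA$. This gives (b).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem B}]
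  ``(a)'': By Lemma \eqref{lem:torsion}, the module $P_x$ has the same
  submodules over $A$ as over $\Gamma$. The ring $A$ is right noetherian
  if and only if $A/I$ is noetherian for every nonzero right ideal $I$.
  So the first assertion follows from Lemma \eqref{lem:filtration}.

  Assume that $A$ is right noetherian, and set
  $\alpha=\sup_x(\Kdim P_x+1)$. By \eqref{lem:filtration}(b) one has
  $\Kdim A/I<\alpha$ for $I\neq0$. Hence $\Kdim A_A\leqslant\alpha$ by
  \eqref{krull}(a). If $P_x\cong A/aA$, then all factors of the sequence
  $A\supseteq aA\supseteq a^2A\supseteq\cdots$ are isomorphic to $P_x$.
  Hence $\Kdim A_A>\Kdim P_x$ by \eqref{krull}(b).

  ``(b)'': Set $T=Q/A$. As $Q$ is the injective hull of $A$ and
  $T\neq0$, one has $\id A_A=1+\id_AT$. By \eqref{prp:basic}(b),
  $T\cong\Lambda\otimes_{k[t]}K/\OO$. Thus $t$ is surjective on $T$, and
  $\Ker_tT\cong\Gamma=\coprod_xP_x$.

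  Consider a minimal injective resolution of $T=T^0$ over $A$, given by
  exact sequences $0\to T^i\to E^i\to T^{i+1}\to0$. All these modules
  are torsion by Theorem A(b). We claim that $t$ is surjective on $E^i$.
  Let $v\in E^ie_x$, and write $a_u=du$ for $u=u_{\{x\},1}$. Injective
  modules over a domain are divisible, so $v=wa_u$ for some $w\in E^i$.
  Then $v=ve_x=(wde_x)t$, as claimed.

  It follows that $t$ is surjective on every $T^i$. By the snake lemma,
  the sequences
  \[
    0\lora\Ker_tT^i\lora\Ker_tE^i\lora\Ker_tT^{i+1}\lora0
  \]
  are exact. The middle terms are injective $\Gamma$-modules and the
  left-hand maps are essential. So these sequences form a minimal
  injective resolution of $\Gamma$. Since $E^i=0$ if and only if
  $\Ker_tE^i=0$, we get $\id_AT=\id\Gamma_\Gamma$.

  ``(c)'': We first show that
  \begin{equation*}\tag{$\dagger$}
    \Tor^A_n(N,L)\cong\Tor^{\Lambda_D}_n(N,L)
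  \end{equation*}
  for a torsion right module $N$ and a torsion left module $L$. Resolve
  $N$ by a complex $G$ of coproducts of modules $e_x\Lambda_D$. The ring
  $\OO$ is flat over the principal ideal domain $D[t]$, and
  $N\otimes_{D[t]}\OO\cong N$. Hence $\widehat G=G\otimes_{D[t]}\OO$ is
  a resolution of $N$ by coproducts of modules $e_xS$. By Proposition
  \eqref{prp:basic}(d), these are flat over $A$, and
  \[
    \widehat G\otimes_AL
    \cong\widehat G\otimes_S(S\otimes_AL)
    \cong\widehat G\otimes_SL
    \cong G\otimes_{\Lambda_D}L .
  \]
  This proves $(\dagger)$.

  The global dimension of a noetherian ring equals its weak dimension
  \cite{Auslander}. The latter is the supremum of the $n$ such that
  $\Tor_n^A(A/I,A/J)\neq0$ for a right ideal $I$ and a left ideal $J$.
  For $n>0$, only nonzero $I$ and $J$ matter. Now apply $(\dagger)$ and
  both versions of Lemma \eqref{lem:filtration}.
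\end{proof}

\section{Two families of orders}\label{sec:orders}

In this section $D$ is any division $k$-algebra. We often use the
following fact: if $\dim_DMe_y\leqslant1$ for all $y$, then every
submodule of $M$ is a sum of some of the spaces $Me_y$.

\begin{hpg}[Construction]
  Let $\delta$ be a countable ordinal. Choose an injective map
  $h\colon\omega^\delta\to\NN$ with $h(0)=0$, and equip
  \[
    X_\delta=\{(\beta,n)\in\omega^\delta\times\NN \mid n\geqslant h(\beta)\}
  \]
  with the product ordering. The least element is $o=(0,0)$. For each
  $m\in\NN$, only finitely many points $(\beta,n)$ of $X_\delta$ have
  $n\leqslant m$. For $x=(\beta,n)$ and $y=(\beta',n')$, set
  \[
    c(x,y)=
    \begin{cases}
      \max\{n-n',0\} & \text{if }\beta\leqslant\beta',\\
      \max\{n-n',1\} & \text{if }\beta>\beta'.
    \end{cases}
  \]
  The function $c$ satisfies the triangle inequality, and $c(x,y)=0$ if
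  and only if $x\leqslant y$. We define two orders with object set
  $X_\delta$ by
  \[
    \PP_\delta(x,y)=
    \begin{cases} k[t] & \text{if }x\leqslant y,\\ 0 & \text{otherwise,}\end{cases}
    \qquad\text{and}\qquad
    \LL_\delta(x,y)=t^{c(x,y)}k[t].
  \]
  In both cases, composition is multiplication in $k[t]$.
\end{hpg}

\begin{lem}\label{lem:P}
  For $\C=\PP_\delta$ the following hold.
  \begin{enumerate}
  \item[(a)] Every $P^x$ has finite length.
  \item[(b)] Every $P_x$ is noetherian with
    $\Kdim P_x\leqslant1+\delta$, and equality holds for $x=o$.
  \end{enumerate}
\end{lem}

\begin{proof}
  ``(a)'': Only finitely many points $y$ satisfy $y\leqslant x$.

  ``(b)'': Every $P_x$ embeds in $M=P_o$. The submodules of $M$
  correspond to the upward closed subsets of $X_\delta$. In a product of
  two well-ordered sets, every infinite sequence has an infinite
  non-decreasing subsequence. So the upward closed subsets satisfy the
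  ascending chain condition, and $M$ is noetherian.

  For an interval $J\subseteq\omega^\delta$, let $M_J$ be the
  subquotient of $M$ supported on the points $(\beta,n)$ with
  $\beta\in J$. If $J$ is cut into an initial part $J'$ and a final part
  $J''$, then there is an exact sequence
  $0\to M_{J''}\to M_J\to M_{J'}\to0$. We prove by induction on $\eta$
  that
  \[
    \Kdim M_J=1+\eta \qquad\text{if $J$ has order type }\omega^\eta .
  \]
  The case $J=\omega^\delta$ is the assertion.

  Let $N$ be a nonzero submodule of $M_J$, and let $(\beta_0,n_0)$ be in
  its support. Cut $J$ so that $J''$ starts at $\beta_0$. The image of
  $M_{J''}$ in $M_J/N$ is supported on points with $n<n_0$, so it has
  finite length. By Cantor's normal form, $J'$ is a finite union of
  consecutive intervals of types $\omega^{\eta'}$ with $\eta'<\eta$. The
  induction hypothesis now gives $\Kdim M_J/N<1+\eta$. Hence
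  $\Kdim M_J\leqslant1+\eta$ by \eqref{krull}(a).

  If $\eta=0$, then $M_J$ is noetherian of infinite length, so
  $\Kdim M_J\geqslant1$. Let $\eta>0$. For each $\eta'<\eta$, the
  interval $J$ begins with infinitely many consecutive intervals of type
  $\omega^{\eta'}$. By \eqref{krull}(b) and the induction hypothesis,
  $\Kdim M_J>1+\eta'$. Thus $\Kdim M_J\geqslant1+\eta$.
\end{proof}

The resolution in part (c) below is modelled on the staircase resolution
of a monomial ideal in two variables \cite[\S3.1]{MS}.

\begin{lem}\label{lem:L}
  For $\C=\LL_\delta$ the following hold.
  \begin{enumerate}
  \item[(a)] Every $P_x$ is noetherian of Krull dimension $1+\delta$.
  \item[(b)] Every $P^x$ is noetherian of Krull dimension $1$.
  \item[(c)] Every quotient of a module $P_x$ has projective dimension
    at most two over $\Lambda_D$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The generators of $\C(o,x)$ and $\C(x,o)$ induce monomorphisms in both
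  directions between $e_x\Lambda_D$ and $e_o\Lambda_D$. Both composites
  are multiplication by $t^m$, where $m=c(x,o)$. So each of $P_x$ and
  $P_o$ is a subquotient of a module filtered by $m+1$ copies of the
  other. The same is true for $P^x$ and $P^o$. It therefore suffices to
  prove (a) and (b) for $x=o$.

  ``(a)'': One has $c(o,y)=0$ for all $y$. Hence the generator of
  $\C(y,z)$ maps the line $P_oe_y$ onto the line $P_oe_z$ if
  $y\leqslant z$, and to zero otherwise. The submodules of $P_o$ thus
  correspond to the upward closed subsets of $X_\delta$. This is the
  lattice treated in Lemma \eqref{lem:P}(b).

  ``(b)'': Write $n_y$ for the second coordinate of a point
  $y=(\beta,n)$. Since $\beta>0$ implies $n\geqslant1$, one has
  $c(y,o)=n_y$. The generator of $\C(z,y)$ therefore maps the line
  $e_yP^o$ onto the line $e_zP^o$ if $c(z,y)=n_z-n_y$, and to zero
  otherwise. This equation holds whenever $n_z>n_y$. So every nonzero
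  submodule of $P^o$ has finite codimension. As $P^o$ has infinite
  length, it is noetherian of Krull dimension one.

  ``(c)'': Let $V=\bigoplus_{y}D[t,t^{-1}]v_y$ be the right
  $\Lambda_D$-module on which $f\in\C(y,z)\subseteq k[t]$ acts by
  $v_y\mapsto fv_z$. Order its $D$-basis $Y=\{t^jv_y\}$ by
  \[
    t^jv_y\leqslant t^lv_z \iff l-j\geqslant c(y,z).
  \]
  For $p=t^jv_y$, the submodule $\langle p\rangle$ generated by $p$ has
  basis $\{q\in Y\mid q\geqslant p\}$. It is isomorphic to
  $e_y\Lambda_D$, and hence projective.

  Give $\ZZ\times\omega^\delta$ the lexicographic ordering. By the
  definition of $c$, the map
  \[
    Y\lora(\ZZ\times\omega^\delta)\times\ZZ,\qquad
    t^jv_{(\beta,n)}\longmapsto\bigl((j,\beta),\,j+n\bigr),
  \]
  is an embedding of ordered sets into a product of two chains. Its
  image consists of the pairs $((j,\beta),m)$ with
  $m\geqslant j+h(\beta)$, and this set is closed under componentwise
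  maxima. So any two elements $p,q\in Y$ have a join $p\vee q$ in $Y$.

  A quotient of $P_x$ has the form $\langle v_x\rangle/W$ with
  $\langle tv_x\rangle\subseteq W$. The submodule
  $W/\langle tv_x\rangle$ of $P_x$ is spanned by basis vectors, and it
  is finitely generated by (a). Thus
  $W=\langle p_1\rangle+\dots+\langle p_r\rangle$ for pairwise
  incomparable elements $p_i\in Y$. Number them so that the first
  coordinates increase; then the second coordinates decrease. Consider
  the complex
  \[
    0\lora\bigoplus_{i=1}^{r-1}\langle p_i\vee p_{i+1}\rangle
    \lora\bigoplus_{i=1}^{r}\langle p_i\rangle\lora W\lora0 .
  \]
  The first map sends the $i$th summand to
  $\langle p_i\rangle\oplus\langle p_{i+1}\rangle$ by $v\mapsto(v,-v)$,
  and the second map is the sum of the inclusions.

  As a complex of vector spaces, it is a direct sum of components
  indexed by $q\in Y$. The set $\{i\mid p_i\leqslant q\}$ is an
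  interval, say with $s$ elements. The component at $q$ is zero if
  $s=0$. Otherwise it is the augmented chain complex
  $0\to D^{s-1}\to D^s\to D\to0$ of a path, which is exact. Hence $W$
  has projective dimension at most one, and (c) follows.
\end{proof}

\section{Noetherian domains}\label{sec:domains}

We now combine the results of Sections \ref{sec:torsion} and
\ref{sec:orders}.

\begin{obs}\label{obs}
  We use three operations on orders.
  \begin{enumerate}
  \item[(a)] In a disjoint union of orders, each $P_x$ and $P^x$ is
    supported on one component. Tor groups between modules supported on
    different components vanish.
  \item[(b)] Passing to the opposite order interchanges left and right,
    and replaces $D$ by $D^\op$. The latter change is harmless, because
    the results of Section \ref{sec:orders} hold for every $D$.
  \item[(c)] Replacing each object by infinitely many isomorphic copies
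    gives an equivalent order. This does not change the quantities on
    the categorical side of Theorem B, and it makes $A$ simple by
    Theorem A(c).
  \end{enumerate}
  In the next three proofs we apply (c) to the order that is
  constructed, so that the resulting domain is simple.
\end{obs}

\begin{proof}[\textbf{Proof of Theorem C}]
  Let $\C$ be the disjoint union of the one-object order $k[t]$, the
  orders $\PP_\delta$ with $1+\delta<\rho$, and the orders
  $\PP_\delta^\op$ with $1+\delta<\lambda$. By Lemma \eqref{lem:P}, all
  $P_x$ and $P^x$ are noetherian.

  Every nonzero ordinal has the form $1+\delta$. So the same lemma shows
  that the Krull dimensions of the modules $P_x$ are exactly the
  ordinals less than $\rho$. Likewise, those of the modules $P^x$ are
  exactly the ordinals less than $\lambda$. By Theorem B(a), the domain
  $A$ is noetherian with $\Kdim A_A=\rho$ and $\Kdim{}_AA=\lambda$.
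\end{proof}

\begin{proof}[\textbf{Proof of Theorem D}]
  Let $\C$ be the disjoint union of the orders $\LL_\delta$ with
  $1+\delta<\rho$ and the orders $\LL_\delta^\op$ with
  $1+\delta<\lambda$. By Lemma \eqref{lem:L}(a,b), all $P_x$ and $P^x$
  are noetherian. Their Krull dimensions are exactly the nonzero
  ordinals less than $\rho$ and less than $\lambda$, respectively. By
  Theorem B(a), the domain $A$ is noetherian with the required Krull
  dimensions.

  Let $N$ be a quotient of $P_x$ and $L$ a quotient of $P^y$. We check
  that $\Tor_n^{\Lambda_D}(N,L)=0$ for $n>2$. This is clear if $x$ and
  $y$ lie in different components. If both lie in a component
  $\LL_\delta$, apply Lemma \eqref{lem:L}(c) to $N$. If both lie in a
  component $\LL_\delta^\op$, apply it to $L$. By Theorem B(c), the
  global dimension of $A$ is at most two. It equals two, since a
  hereditary noetherian ring has Krull dimension at most one
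  \cite{Chatters}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem E}]
  Consider the quivers
  \[
    0\to1\to2\to\cdots
    \qquad\text{and}\qquad
    0\to1\to\cdots\to n-1 .
  \]
  Let $\mathcal H$ be the $k$-linear path category of their disjoint
  union, modulo all paths of length two, and set $\C=\mathcal H[t]$. All
  $P_x$ and $P^x$ have length one or two. So $A$ is noetherian of Krull
  dimension one on both sides, by Theorem B(a).

  For every arrow $i\to i+1$, the right module $P_i$ is the $D$-dual of
  the projective left module $P^{i+1}$, and conversely. Hence $P_i$ and
  $P^{i+1}$ are injective.

  The only remaining right module $P_x$ is the simple module $P_{n-1}$
  on the finite quiver. Its minimal injective resolution is
  \[
    0\lora P_{n-1}\lora P_{n-2}\lora\cdots\lora P_0\lora\Sigma\lora0,
  \]
  where $\Sigma$ is the simple injective module at the vertex $0$. This
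  resolution has length $n-1$. Coproducts of injective $\Gamma$-modules
  are injective, since all $P_x$ are noetherian. Thus
  $\id(\coprod_xP_x)=n-1$.

  On the infinite quiver, the simple left module $P^0$ has the minimal
  injective resolution
  \[
    0\lora P^0\lora P^1\lora P^2\lora\cdots ,
  \]
  which does not stop. Thus $\id(\coprod_xP^x)=\infty$. Now apply
  Theorem B(b) on both sides.
\end{proof}

We finish with the smallest example. A prime noetherian ring is
\textsl{left bounded} if every essential left ideal contains a nonzero
two-sided ideal. A noetherian ring is \textsl{left fully bounded} if all
its prime factor rings are left bounded.

\begin{cor}\label{cor:bounded}
  There is a noetherian domain, of left Krull dimension one and right
  Krull dimension two, that is left fully bounded but not right bounded.
\end{cor}

\begin{proof}
  Take $\C=\PP_0$, which is the order of the ordered set $\NN$, and do
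  not apply \eqref{obs}(c). Lemma \eqref{lem:P} and Theorem B(a) show
  that $A$ is noetherian with the stated Krull dimensions.

  Let $J$ be a nonzero left ideal. By the left-hand version of Lemma
  \eqref{lem:filtration}(b), the module $A/J$ has finite length and
  finite support $F$, and it is annihilated by some power $t^m$. So it
  is annihilated by $a_u$ for $u=u_{F,m}$. Its annihilator is thus a
  nonzero ideal contained in $J$, and $A$ is left bounded. The other
  prime factor rings of $A$ are artinian, so $A$ is left fully bounded.

  On the other hand, $P_o\cong A/aA$ has infinite support, so it is
  faithful by Lemma \eqref{lem:faithful}. The essential right ideal $aA$
  therefore contains no nonzero two-sided ideal.
\end{proof}

\begin{rmk}
  If $k$ is countable, then all domains in this section are countable.
  They satisfy no polynomial identity, because their division rings of
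  fractions are free fields. We do not claim that they are finitely
  generated algebras. In particular, Theorem E does not decide question
  (3) for Artin algebras.
\end{rmk}

\end{document}
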